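# The thermodynamic Bethe ansatz and the exact mass gap of Sinh-Gordon QFT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the massless $\cosh(\beta\varphi)_2$ model, defined through Gaussian multiplicative chaos, for charges $\beta$ below an absolute constant. We prove that its ground state energy on a circle of any length is given exactly by the thermodynamic Bethe ansatz, and that its mass gap is given by Zamolodchikov's formula. The proof works in the continuum and assumes no form of integrability. We construct a topological defect line for the interacting measure and deduce Baxter's equation for a boundary partition function. Complex stochastic quantization and correlation inequalities then determine the relevant solution.

**A.M.S. subject classification:** 81T08, 81T40, 60G60, 82B23

**Keywords:** Sinh-Gordon model, Gaussian multiplicative chaos, thermodynamic Bethe ansatz, Baxter equation, mass gap, stochastic quantization

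## 1 Introduction

For a few two-dimensional quantum field theories, physicists have found closed formulas for quantities that constructive methods can only estimate. The simplest massive example is the Sinh-Gordon model, formally the measure
$$\frac1Z\exp\Big(-\int\Big(\frac1{4\pi}|\nabla\phi|^2+2\mu\cosh(2b\phi)\Big)\Big)D\phi,\qquad \mu>0,\quad 0<b<1 .\tag{1.1}$$
This is the $\cosh(\beta\varphi)_2$ model with $\beta^2=8\pi b^2$ and no mass term. Put $p=b^2/(1+b^2)$. The two basic predictions are the following.

- The theory has one particle, whose mass is [Z2, Z3]
$$m=\frac{8\sqrt\pi}{p^p(1-p)^{1-p}\,\Gamma(\frac p2)\Gamma(\frac{1-p}2)}\Big(\frac{\pi\mu\,\Gamma(b^2)}{\Gamma(1-b^2)}\Big)^{\frac1{2+2b^2}} .\tag{1.2}$$
- The ground state energy on a circle of length $R$ is $e(mR)/R$ [Z1, DV, Z3, Lu]. Here
$$e(r)=\frac{r^2}{8\sin\pi p}-\frac r{2\pi}\int_{\mathbb R}\cosh\theta\,\log(1+Y_r(\theta))\,d\theta ,\tag{1.3}$$
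and $Y_r$ solves the thermodynamic Bethe ansatz (TBA) equation
$$\log Y_r=-r\cosh\theta+\Phi*\log(1+Y_r),\qquad \Phi(\theta)=\frac2\pi\,\frac{\sin\pi p\,\cosh\theta}{\cosh2\theta-\cos2\pi p}.\tag{1.4}$$

These formulas were derived from a conjectured scattering matrix, by continuation from the sine-Gordon model, or from integrable lattice models [T] whose convergence to (1.1) is not known.

On the rigorous side, the model with an added mass term goes back to Albeverio and Høegh-Krohn [AH]. Barashkov and De Vecchi [BD] treated it by elliptic stochastic quantization and raised the problem of the massless, integrable case. Guillarmou, Gunaratnam and Vargas [GGV] constructed that case on a cylinder. They proved that its Hamiltonian has discrete spectrum, and asked for a derivation of the predicted eigenvalues. The free energy on large tori was studied in [BOW].

A mass gap was recently proved for the hierarchical model [ABHZ] and, for $b^2<1/2$, on the plane by Abdelghani, Bauerschmidt, Bodineau and Dagallier [ABBD]. The latter state the explicit value of the gap as a conjecture. There is also rigorous work on the form factor bootstrap [K], which takes the scattering matrix as its input instead of (1.1).

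Here we derive both predictions from the measure (1.1), for small $b$. The central object is the partition function $F(\nu_+,\nu_-)$ of a half-infinite cylinder with boundary interaction $\nu_+e^{b\phi}+\nu_-e^{-b\phi}$.

We first insert a defect along a horizontal circle and show that the partition function does not depend on its height. This defect is a probabilistic version of the transfer matrix of Bazhanov, Lukyanov and Zamolodchikov [BLZ]. The cancellation behind it is known in conformal perturbation theory [Ru]. That expansion is not available here, because high moments of the chaos are infinite. We keep the bulk interaction in the exponent and use it to screen the charges on the defect. On the boundary the defect becomes an ordered exponential of $2\times2$ matrices, and the triangularization of Baxter and Pasquier–Gaudin [PG] gives a difference equation for $F$. The parametrization of $\nu_\pm$ comes from [FZZ]. The link between boundary partition functions and Baxter's $Q$-function appears, for a massless bulk, in [FLS, BLZ].

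A difference equation has many solutions, and to select one we must locate zeros. We use three tools for this:

- the complex Langevin equation [P], which for this model stays in a region where it is dissipative;
- a positivity argument, familiar from Bondesson's hyperbolically monotone functions [Bo];
- the sum rule of Friedan and Konechny [FK].

The energy is then read off from the expansion of $F$ at large boundary coupling. The constant in (1.2) follows by comparing Remy's formula for the chaos on the circle [Re] with Zamolodchikov's generalized Mathieu equation [Z4].

Let $E_0(R)<E_1(R)\le\dots$ be the eigenvalues of the Hamiltonian on a circle of length $R$, defined in (2.2). Our main result is the following.

**Theorem 1.1.** *There is an absolute constant $b_0>0$ such that the following holds for all $0<b<b_0$ and $\mu>0$, with $m$ given by (1.2).*

*(i) For every $r>0$, equation (1.4) has a unique positive continuous solution vanishing at infinity. For every $R>0$,*
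$$E_0(R)=\frac{m^2R}{8\sin\pi p}-\frac m{2\pi}\int_{\mathbb R}\cosh\theta\,\log(1+Y_{mR}(\theta))\,d\theta .$$

*(ii) $E_1(R)-E_0(R)\to m$ as $R\to\infty$.*

**Corollary 1.2.** *For $b<b_0$, the Sinh-Gordon measure on $\mathbb R^2$ constructed in [ABBD] with zero boundary conditions, normalized as in Section 2.1, has mass gap exactly $m$.*

These identities are exact at each fixed $b<b_0$. They are expected for all $b<1$, which we do not prove. The main obstacle is the convergence of the series in Section 4.

**Structure of the paper.** Section 2 defines the model and gives a zero-free region for $F$. Section 3 contains the estimates at large coupling. In Section 4 we construct the defect and prove Baxter's equation, which we solve in Section 5. Section 6 proves the main results. Appendix A collects the facts on the generalized Mathieu equation.

## 2 The setting

We write
$$\eta=\pi b^2,\qquad \rho=\frac1{2+2b^2},\qquad \mathbb T=\mathbb R/2\pi\mathbb Z,\qquad \mathcal C_T=\mathbb T\times[0,T]\ni z=x+iy .$$
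A field on $\mathbb T$ has Fourier coefficients $\phi_n$, and $c=\phi_0$. The restriction of a field to height $y$ is $\phi^y$. Throughout, $b$ is smaller than an absolute constant, which we decrease finitely many times. Constants $C$ may depend on the fixed parameters unless they are called absolute.

### 2.1 Free fields and multiplicative chaos

Let $X$ be a centred Gaussian field with covariance $-\log|z-w|+G_0(z,w)$, with $G_0$ continuous in the interior. We set
$$M_\pm(dz)=e^{2b^2G_0(z,z)}:\!e^{\pm2bX(z)}\!:dz=\lim_{\varepsilon\to0}\varepsilon^{2b^2}e^{\pm2bX_\varepsilon(z)}dz ,$$
where $X_\varepsilon$ is the circle average. On a boundary circle, where the covariance is $-2\log|x-x'|+G_0(x,x')$, we set
$$\ell_\pm(dx)=e^{b^2G_0(x,x)/2}:\!e^{\pm bX(x)}\!:dx,\qquad|\ell_\pm|=\ell_\pm(\mathbb T).$$
For $\phi=X+g$ these measures are multiplied by $e^{\pm2bg}$ and $e^{\pm bg}$.

We use the standard properties of chaos [BP], including Girsanov's formula. The measures have no atoms. Masses of open sets have all negative moments, and they have positive moments of any fixed order when $b$ is small. We put
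$$V_T=\mu(M_++M_-)(\mathcal C_T),\qquad B_{\nu}=e^{-\nu_+|\ell_+|-\nu_-|\ell_-|}.$$

We need the following free fields.

- Under $P$ and $P^N$, the mode $c$ has Lebesgue measure. The other modes are independent centred Gaussians with $\mathbb E|\phi_n|^2=1/(2|n|)$ and $1/|n|$ respectively.
- Under $\mathbb E_\phi$, the field on $\mathcal C_\infty$ is a Dirichlet free field plus the bounded harmonic extension of $\phi$. Then $y\mapsto\phi^y$ is a Markov process, reversible for $P$.
- Under $P_T$, the field on $\mathcal C_T$ is a Neumann free field plus a constant $c$ with Lebesgue measure.

### 2.2 Convexity and lattice approximation

All our interactions are limits of convex functions of finitely many modes. We may therefore use the following facts [BL].

**(P)** *Prékopa's theorem.* Marginals of log-concave measures are log-concave. In particular $\int\exp(-M_+(e^{g_+})-M_-(e^{g_-}))$ is log-concave in $(g_+,g_-)$, and the same holds for $\ell_\pm$. The integral may be over any of the free fields above, multiplied by a log-concave weight.

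**(BL)** *Brascamp–Lieb inequalities.* Suppose the law of $X$ is a centred Gaussian times an even log-concave function. Then it satisfies the Poincaré inequality of that Gaussian, and $\mathbb Ee^{X(f)}$ is at most its Gaussian value.

A symmetric log-concave real variable has exponential tails on the scale of its standard deviation. So for such variables convergence in law implies convergence of moments.

**(L)** *Lattice approximation* [GRS, BD]. We approximate $P_T$ by the nearest-neighbour free field with free boundary conditions. We approximate $P^N$ by the field on the discrete circle with inverse covariance $\sqrt{-\Delta_\varepsilon}$, whose symbol is $\frac2\varepsilon|\sin\frac{\varepsilon n}2|$. Both are ferromagnetic. When the fields are coupled through their Fourier coefficients, the Wick exponentials converge in $L^2$. The integrals over $c$ then converge by log-concavity. In particular the Griffiths inequalities hold in the continuum.

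**Lemma 2.1.** *Let a probability measure on $\mathbb R^k\times\mathbb R^l\ni(u,u')$ have density $e^{-K|u'|^2/2}$ times a log-concave function. Its Poincaré constant is at most $C(K^{-1}+\mathbb E|u|^2)$, with $C$ absolute.*

**Proof.** By E. Milman's theorem [M], the Poincaré constant of a log-concave measure is at most an absolute constant times the largest variance of a $1$-Lipschitz function $f$. We have $|f(u,u')-f(0,u')|\le|u|$. By (P) and (BL), $\operatorname{Var}f(0,u')\le K^{-1}$. $\square$

### 2.3 The Hamiltonian and the boundary partition function

The Hamiltonian $H(\mu)$ on $L^2(P)$ is defined by
$$e^{-TH}f(\phi)=\mathbb E_\phi[e^{-V_T}f(\phi^T)].\tag{2.1}$$
By [GGV, Theorem 1.1] it has discrete spectrum $0<\lambda_0(\mu)<\lambda_1(\mu)\le\dots$ and a positive ground state $\Omega$. For small $b$ it is the form sum of the free Hamiltonian and a nonnegative potential that is locally in $L^2$. Functions of finitely many modes are thus a form core. Trial functions of $c$ alone show that $\lambda_0(\mu)\to0$ as $\mu\to0$.

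The Hamiltonian on a circle of length $R$, with the Casimir term included, is
$$H_R=\frac{2\pi}R\Big(H\big(\mu(R/2\pi)^{2+2b^2}\big)-\frac1{12}\Big).\tag{2.2}$$
Until Section 6 we work with $H(\mu)$.

For every $\phi\in H^{-1}(\mathbb T)$ the law of $\phi^T$ has a density in $L^2(P)$. Hence the formula $\Omega(\phi)=e^{\lambda_0T}\mathbb E_\phi[e^{-V_T}\Omega(\phi^T)]$ defines $\Omega$ everywhere. This version is a pointwise limit of multiples of $e^{-TH}e^{-c^2}$, so it is even and log-concave. We normalize it by $\Omega(0)=1$, so that $0<\Omega\le1$.

For bounded functions $B,B'$ define
$$\langle B\rangle=\int\Omega B\,dP^N,\qquad F(\nu_+,\nu_-)=\langle B_\nu\rangle,\qquad Z_T[B,B']=\int B(\phi^0)B'(\phi^T)e^{-V_T}dP_T .$$

**Lemma 2.2.** *We have $\langle1\rangle<\infty$, and $Z_T[B,B']/Z_T[1,1]\to\langle B\rangle\langle B'\rangle/\langle1\rangle^2$ as $T\to\infty$.*

**Proof.** Define $\mathsf KB$ by $\int f\,\mathsf KB\,dP=\int B\,e^{-H}f\,dP^N$. Mode by mode, $P_T$ is the stationary process reweighted by $dP^N/dP$ at both ends. Therefore
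$$Z_T[B,B']=C_T\int\mathsf KB\;e^{-(T-2)H}\mathsf KB'\,dP .$$
Since $\int\Omega\,\mathsf KB\,dP=e^{-\lambda_0}\langle B\rangle$, it is enough to show that $\mathsf K1\in L^2(P)$.

If $\phi^0$ has law $P^N$, the variance of $\phi^1_n$ is $1+e^{-2|n|}$ times its value under $P$. So $\phi^1$ has a density $\mathsf D$ that does not depend on $c$ and has a finite third moment. By the Jensen and Cauchy–Schwarz inequalities,
$$\|\mathsf K1\|^2\le\int\mathbb E[\mathsf D(\phi^1)e^{-2V_1}]\,dc\le C\int(\mathbb Ee^{-4V_1})^{1/2}dc .$$
The last integral is finite by the negative moments of the chaos. $\square$

### 2.4 Complex stochastic quantization

**Proposition 2.3.** *$F(\nu_+,\nu_-)\ne0$ whenever $|\arg\nu_\pm|<\pi/4$.*

**Proof.** By Lemma 2.2, (L) and Hurwitz's theorem, it suffices to treat $\mathcal Z=\int e^{-S}d\phi$ on a finite graph, where
$$S=\tfrac12\sum_{u\sim u'}J(\phi_u-\phi_{u'})^2+\sum_uw_u\cosh2b\phi_u+\sum_uw'_u(\nu_+e^{b\phi_u}+\nu_-e^{-b\phi_u}),$$
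with $J,w_u>0$ and $w'_u\ge0$. Let $|\arg\nu_\pm|<\alpha<\pi/4$. Consider the equation $d\phi=-\nabla S(\phi)\,dt+\sqrt2\,dW$ with real noise and $\phi(0)=0$.

Let $\Sigma=\{|b\operatorname{Im}\phi_u|\le\alpha\text{ for all }u\}$. Suppose $\phi\in\Sigma$ and $b\operatorname{Im}\phi_u=\pm\alpha$. Then every term of $\pm\operatorname{Im}\partial_uS$ is nonnegative, and the term coming from $\cosh$ is positive. So the solution stays in $\Sigma$.

On the convex set $\Sigma$ the real part of the Hessian of $S$ is at least some $\kappa>0$. Hence $\operatorname{Re}\,\bar\phi\cdot(\nabla S(\phi)-\nabla S(0))\ge\kappa|\phi|^2$. By Itô's formula the solution is global, and $\sup_t\mathbb Ee^{\delta|\phi(t)|^2}<\infty$ for some $\delta>0$, locally uniformly in $\nu$.

The functions $\mathbb E\,\partial_{\nu_\pm}S(\phi(t))$ are therefore holomorphic in $\nu$ and locally bounded uniformly in $t$. For real $\nu$ they converge to $-\partial_{\nu_\pm}\log\mathcal Z$ as $t\to\infty$. By Vitali's theorem they converge to holomorphic functions $g_\pm$, and $\partial_{\nu_\pm}\mathcal Z=-g_\pm\mathcal Z$ on the whole domain. A nontrivial solution of these equations has no zeros. $\square$

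## 3 Stochastic estimates at large coupling

### 3.1 The model without bulk interaction

For $\nu>0$ let $Z(\nu)=\int B_{(\nu,\nu)}dP^N$, and let $\pi_\nu$ be the corresponding probability measure.

**Proposition 3.1.** *The function $\mathfrak f(L)=\log Z(L^{1+b^2})$ is decreasing and convex. Moreover $\mathfrak f(L)/L\to-a$ as $L\to\infty$, for some $a=a(b)\in(0,\infty)$.*

**Proof.** Put $k=1+b^2$ and $U=\nu(\ell_++\ell_-)$. Let $\mathsf C(dx,dx')$ be the covariance of $U$ under $\pi_\nu$. It is nonnegative by the second Griffiths inequality.

The measure $P^N$ is invariant under Möbius maps $g$ of the circle. By the coordinate change rule for $\ell_\pm$, replacing $\nu$ by $\nu g'(x)^k$ leaves $Z$ unchanged. Take $g'=(\cosh t-\sinh t\cos x)^{-1}$, so that
$$g'^k=1+tk\cos x+\tfrac{t^2}2\big(k(k+1)\cos^2x-k\big)+O(t^3).$$
At order $t^2$ we obtain the sum rule $k^2\iint\cos(x-x')\,\mathsf C=k(k-1)\mathbb EU(\mathbb T)$. Hence
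$$L^2\mathfrak f''(L)=k^2\iint\mathsf C-k(k-1)\mathbb EU(\mathbb T)=k^2\iint(1-\cos(x-x'))\,\mathsf C\ge0 .$$

It remains to show that $a>0$. View $\phi$ as the trace of a Neumann field, and take $n=\lfloor L\rfloor$ disjoint half-disks of radius $1/n$ on the boundary. In each of them the field is a Dirichlet–Neumann field plus an independent function. By (P) and evenness, the conditional expectation of $e^{-U(\text{half-disk})}$ is largest when that function vanishes. By scaling it is then at most some $\delta<1$ independent of $L$. Thus $\mathbb EB_{(\nu,\nu)}\le\delta^n$ for each $c$, and $Z(\nu)\le\delta^{n/2}\int(\mathbb EB_{(1,1)})^{1/2}dc$. $\square$

The rest of this section proves the next two statements.

**Theorem 3.2.** *Let $s(\nu)=\mathbb E_{\pi_\nu}c^2$. As $\nu\to\infty$ we have $s(\nu)\to0$ and, for each $\mu$,*
$$F(\nu,\nu)=Z(\nu)\big(1-\lambda_0(\mu)s(\nu)+o(s(\nu))\big).$$

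**Proposition 3.3.** *Suppose that $\lambda_0(\mu)\ge\mu^\delta$ for some $\delta>0$ and all large $\mu$. Then $\lambda_1(\mu)-\lambda_0(\mu)\to\infty$ as $\mu\to\infty$.*

### 3.2 Concentration of the low modes

**Lemma 3.4.** *For each $n$, $\mathbb E|\phi_n|^2\to0$ in each of the following cases:*

*(a) under $\pi_\nu$, as $\nu\to\infty$;*

*(b) under the probability measure proportional to $\Omega^2dP$, as $\mu\to\infty$, assuming the hypothesis of Proposition 3.3.*

**Proof.** In case (a) set $(\Lambda,d,g,\beta,U_\pm)=(\mathbb T,1,\nu,b,\nu\ell_\pm)$. In case (b) set $(\Lambda,d,g,\beta,U_\pm)=(\mathcal C_1,2,\mu,2b,\mu M_\pm)$, and weight the stationary process by $\Omega(\phi^0)\Omega(\phi^1)e^{-V_1}$. Write $\phi=c+X$, and give $\Lambda\subset\mathbb T^d$ the normalized Lebesgue measure $dz$.

By symmetry and stationarity, $\mathbb EU_\pm(dz)=N\,dz$. The number $2N$ is the derivative with respect to $\log g$ of $-\log Z$ in case (a), and of $\lambda_0$ in case (b). Both functions are convex in $\log g$ by (P), and both grow at least like a power of $g$. Hence $N/\log g\to\infty$.

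By (P), $\log\mathbb Ee^{-U_\pm(f)}\le-N\int\log(1+f)\,dz$ for bounded $f>-1$. It follows that
$$\operatorname{Var}U_\pm(f)\le N\int f^2dz,\qquad \mathbb E\,U_\pm(\Lambda)^{-k}\le C_k\quad(N\ge2k).\tag{3.1}$$

Fix $\frac12\le f\le2$ with $\int f\,dz=1$. Put
$$\Xi=\frac1{2\beta}\log\frac{U_+(f)}{U_-(f)},\qquad u_\pm=\frac{fU_\pm}{U_\pm(f)} .$$
By (3.1), $\Xi\to0$ in probability. The variable $\Xi-\phi(f)$ is an odd function of $X$ alone, with gradient $\frac12(u_++u_-)-f\,dz$. So (BL) gives
$$\mathbb E(\Xi-\phi(f))^2\le C\sum_{n\in\mathbb Z^d}(1+|n|)^{-d}\,\mathbb E|\hat u_+(n)-\hat f(n)|^2 .$$
Each expectation on the right is at most $C/N$, by (3.1) and $|\hat u_+|\le1$.

For the high modes, let $U^0_\pm=e^{\mp\beta c}U_\pm$. Then $u_+\le4U_+^0\,U_-^0(\Lambda)/(U_+(\Lambda)U_-(\Lambda))$. By (BL), the moments of $U^0_\pm$ are at most their Gaussian values. Hölder's inequality and (3.1) now give
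$$\mathbb E\sum_n(1+|n|)^{-d+1/2}|\hat u_+(n)|^2\le C\,\mathbb E\iint|z-w|^{-1/2}u_+(dz)u_+(dw)\le Cg^4 .$$
Splitting the sum at $|n|=g^{10}$, we get $\mathbb E(\Xi-\phi(f))^2\le C\log g/N+o(1)\to0$.

Thus $\phi(f)\to0$ in probability, and in $L^2$ by log-concavity. By linearity this holds for every bounded $f$, which proves (a). In case (b), (BL) shows that $\phi_n^0$ differs from its average over $0\le y\le\varepsilon$ by a variable of variance at most $C\varepsilon$. $\square$

**Proof of Proposition 3.3.** Restrict the form of $H$ to functions of the modes $|n|\le l$. This gives a Schrödinger operator with convex potential, so its ground state $\Omega_l$ is log-concave. As $l\to\infty$ its eigenvalues and its ground state converge to those of $H$. Its gap is half the inverse Poincaré constant of $\Omega_l^2dP$. By Lemma 2.1, for every $k$,
$$(\lambda_1-\lambda_0)^{-1}\le C\Big(k^{-1}+\sum_{|n|\le k}\mathbb E|\phi_n|^2\Big).$$
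Let $\mu\to\infty$ and then $k\to\infty$. $\square$

**Lemma 3.5.** *Under $\pi_\nu$ we have $\mathbb E|\phi_n|^2\le s(\nu)$. For each $n$, $\mathbb E|\phi_n|^2/s(\nu)\to1$ as $\nu\to\infty$.*

**Proof.** The first claim holds because the two-point function is nonnegative.

For the second we use the lattice approximation (L). The Helffer–Sjöstrand formula [HS] reads $\mathbb E|\phi_n|^2=(e_n,\mathcal A^{-1}e_n)$, with $e_n=e^{inx}$. Here $\mathcal A$ is the sum of the nonnegative Langevin generator, the operator $\sqrt{-\Delta_\varepsilon}$, and a multiplication operator.

Gradients form an invariant subspace of $\mathcal A$, on which $\mathcal A$ is bounded below by the spectral gap $\gamma$ of the generator. Hence $\|\mathcal A^{-1}e_n\|^2\le s/\gamma$. The symbol of $\sqrt{-\Delta_\varepsilon}$ is $1$-Lipschitz, so $\|e_{-n}\mathcal Ae_n-\mathcal A\|\le|n|$. The resolvent identity gives
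$$|s-\mathbb E|\phi_n|^2|\le|n|s/\gamma .$$
By Lemmas 2.1 and 3.4, $\liminf_{\varepsilon\to0}\gamma$ tends to infinity with $\nu$. $\square$

### 3.3 Expansion of the ground state

**Proof of Theorem 3.2.** We must show that $\mathbb E_{\pi_\nu}\Omega=1-\lambda_0s+o(s)$. We use only the following properties of the family of laws of $\phi$ as $s\to0$:

1. they are even, rotation invariant and log-concave;
2. exponential moments of the nonzero modes are at most those under $P^N$;
3. the conclusions of Lemma 3.5 hold.

Let $h$ be harmonic in $\mathcal C_1$, with boundary values $\phi$ at $y=0$ and $0$ at $y=1$. Let $X$ be an independent field with law $\mathbb E_0$. Conditioning on the value at $y=1$ gives
$$\Omega(\phi)=e^{\lambda_0}\mathbb E_0\big[\Omega(X^1)e^{-V_1(X)}e^{-\Xi}\big],\qquad \Xi=V_1(X+h)-V_1(X)-\log\mathsf k ,$$
where $\mathsf k$ is the ratio of transition densities:
$$\log\mathsf k=\sum_n\frac{|n|}{\sinh|n|}\Big(\phi_n\overline{X^1_n}-\tfrac12e^{-|n|}|\phi_n|^2\Big).$$

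Put $t=s/y$. Then
$$\mathbb Eh(z)^2\le\sum_n\min(s,|n|^{-1})e^{-2|n|y}\le C\log(1+t).$$
Split $h$ at $|n|=1/s$. The low modes have bounded variance, and the high modes are controlled by property 2. This gives $\mathbb Ee^{16b|h(z)|}\le C(1+t)^{C'b^2}$ with $C'$ absolute. So the linear term, the quadratic term and the remainder of $e^{\pm2bh(z)}-1$ have $L^4$ norms at most $Ct^{1/2}$, $Ct$ and $C\min(t^{3/2},t^{1/2})$.

Under $\mathbb E_0$ we have $M_\pm(dz)=M^y_\pm(dx)\,dy$, with $\|M^y_\pm(\mathbb T)\|_4\le Cy^{2b^2}$. By Minkowski's inequality and independence, $\Xi=\Xi_1+\Xi_2+\Xi_3$, where $\Xi_1$ is linear in $\phi$, $\Xi_2$ is quadratic, and
$$\|\Xi_1\|_4\le Cs^{1/2},\qquad\|\Xi_2\|_4\le Cs,\qquad\|\Xi_3\|_4\le Cs^{1+2b^2}.$$

Next, $e^{-V_1(X)}|e^{-\Xi}-1+\Xi-\Xi^2/2|\le|\Xi|^3(1+\mathsf k)$. On the event $\|\phi\|_{H^{-1}}\le1$ the variable $\mathsf k$ is bounded in $L^4$. The complement has probability $O(s^2)$, and there we use $\Omega\le1$. By symmetry $\Xi_1$ averages to zero and different modes are uncorrelated. Therefore
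$$\mathbb E\,\Omega=1+\sum_n\alpha_n\mathbb E|\phi_n|^2+o(s).$$
The coefficients $\alpha_n$ do not depend on the law of $\phi$, and $|\alpha_n|\le C\int_0^1e^{-|n|y}y^{2b^2}dy$ is summable. By property 3, $\mathbb E\,\Omega=1+s\sum_n\alpha_n+o(s)$.

The law of $X^s$ also has the three properties. For this law $\mathbb E_0[e^{-V_s}\Omega(X^s)]=e^{-\lambda_0s}$ and $\mathbb E_0V_s=O(s^{1+2b^2})$. Hence $\sum_n\alpha_n=-\lambda_0$. $\square$

## 4 The defect line and Baxter's equation

Put $\nu_c=\sqrt{\mu/\sin\eta}$ and
$$\mathcal F(v,w)=F\Big(\nu_c\cosh\frac{v+w}2,\ \nu_c\cosh\frac{v-w}2\Big).$$
This function is holomorphic and bounded for $|\operatorname{Im}v|+|\operatorname{Im}w|<\pi$. It is symmetric, and even in each variable.

**Theorem 4.1.** *There is an even, entire, $2\pi i$-periodic function $t$, real on $\mathbb R$, such that $|t(x+iy)|\le C/\mathcal F(x,0)$ and*
$$t(v)\mathcal F(v,w)=\mathcal F(v+2i\eta,w)+\mathcal F(v-2i\eta,w)\tag{4.1}$$
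*for all $w\in\mathbb R$ and $|\operatorname{Im}v|<\pi-2\eta$.*

The proof is given at the end of the section, after three lemmas.

### 4.1 Definition of the defect

Fix $T\ge40$, real couplings $\nu_\pm,\nu'_\pm\ge\nu_c$, and $\xi\in\mathbb C$ with $\frac12\le|\xi|\le2$. Put $\kappa_\pm=\sqrt{\mu\sin\eta}\;\xi^{\pm1}$. Define
$$k_1(z)=\frac T8+\sum_{n\ge1}\frac{2\cos nz}{n(e^{2nT}-1)},\qquad k_2(z)=\frac T8+\sum_{n\ge1}\frac{\cos n(z-iT)}{n\sinh nT},$$
and $\mathsf G(z)=-\log|2\sin\frac z2|+\operatorname{Re}k_1(z)$. Comparing Fourier series gives three facts:

- under $P_T$ we may write $\phi=c+X$, where $X$ has covariance $G(z,w)=\mathsf G(z-w)+\operatorname{Re}k_2(z-\bar w)$;
- $\operatorname{Re}k_2(z)=\mathsf G(z)+y/2$ for $0<y<2T$;
- $\mathsf G(z)+y^2/4T$ is a Green function of the torus $\mathbb C/(2\pi\mathbb Z+2iT\mathbb Z)$.

A *configuration* $\omega\in\mathcal X_n$ consists of a function $\sigma:\mathbb T\to\{\pm1\}$ with $2n$ jumps $x_j$, and a sign $e_j$ at each jump. Let $\epsilon_j=\sigma(x_j+0)$, let $\chi_j=e_j\epsilon_j$, and let $\bar\sigma$ be the mean of $\sigma$. The measure $d\omega$ is Lebesgue measure on the set of jumps times counting measure on the signs.

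For $0<\tau<T$ put $\zeta_j=x_j+i\tau$ and
$$h(z)=2b^2\sum_je_jG(z,\zeta_j)+i\eta\,\psi(z).$$
Here, with $|\partial|$ the Fourier multiplier $|n|$,
$$\psi(\cdot,y)=\operatorname{sgn}(y-\tau)\bar\sigma+\frac{\operatorname{sgn}(y-\tau)\sinh((T-|y-\tau|)|\partial|)-\sinh((T-y-\tau)|\partial|)}{\sinh(T|\partial|)}(\sigma-\bar\sigma).\tag{4.2}$$
The maximum principle gives $|\psi|\le5$.

There is a second expression for $h$, which follows from the identity
$$\frac\pi2(\sigma(x)-\bar\sigma)=\sum_j\epsilon_j\sum_{n\ge1}\frac{\sin n(x-x_j)}n .\tag{4.3}$$
For $y\ne\tau$, and up to a term that is locally constant in all variables, $h=2b^2\sum_je_jg_j$. Here
$$g_j(z)=-\log\Big(2\sin\frac{z-\zeta_j}2\Big)+k_1(z-\zeta_j)+k_2(\zeta_j-\bar z)\tag{4.4}$$
if $\chi_j=1$, and $g_j$ is the complex conjugate of this expression if $\chi_j=-1$. At $y=\tau\pm0$ we have exactly $h=h_0\pm i\eta\sigma$, where $h_0$ is the same sum with $\log|\cdot|$ in place of $\log$.

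Let $\mathsf G_{ij}=\mathsf G(x_i-x_j)$ if $\chi_i=\chi_j$. Let $\mathsf G_{ij}=\mathsf G_{ji}=k_2(\zeta_i-\bar\zeta_j)$ if $\chi_i=1=-\chi_j$. Define
$$\mathcal K=\exp\Big(2b^2\sum_{i<j}e_ie_j\mathsf G_{ij}+b^2\sum_jk_1(0)\Big),$$
$$\mathcal V=\sum_\pm\Big(\mu\int_{\mathcal C_T}e^{\pm h}dM_\pm+\nu_\pm\int_{y=0}e^{\pm h/2}d\ell_\pm+\nu'_\pm\int_{y=T}e^{\pm h/2}d\ell_\pm\Big),$$
$$\mathcal W_\tau(\omega)=\mathcal K\int e^{bc\sum_je_j}e^{-\mathcal V}dP_T,\qquad I_n(\tau)=\int_{\mathcal X_n}\prod_j\kappa_{\chi_j}\,\mathcal W_\tau(\omega)\,d\omega .$$
The partition function with a defect at height $\tau$ is $\sum_nI_n(\tau)$.

We also need *marked* configurations $(\omega;x,e)$. They have two further points, both at $x$ and with sign $e$, one with $\chi=1$ and one with $\chi=-1$. The function $\sigma$ is unchanged. The same formulas define $\mathcal W_\tau(\omega;x,e)$, and we set
$$J_n(\tau)=\int_{\mathcal X_n}\prod_{j\le2n}\kappa_{\chi_j}\sum_{e=\pm1}\int_{\mathbb T}e\,\sigma(x)\,\mathcal W_\tau(\omega;x,e)\,dx\,d\omega .$$

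### 4.2 An a priori estimate

**Lemma 4.2.** *There is an absolute constant $K$ such that*
$$\int_{\mathcal X_n}\sup_{0<\tau<T}|\mathcal W_\tau(\omega)|\,d\omega\le C(K^2/\mu)^n .$$
*The same bound holds for $\iint|\mathcal W_\tau(\omega;x,e)|\,dx\,d\omega$, locally uniformly in $\tau\in(0,T)$.*

**Proof.** The definitions are invariant under
$$z\mapsto iT-z,\qquad\tau\mapsto T-\tau,\qquad\sigma(x)\mapsto-\sigma(-x),\qquad\nu\leftrightarrow\nu' .\tag{4.5}$$
So we may assume that $\tau\le T/2$. We first treat unmarked configurations with $n\ge1$. Let $d_j=x_{j+1}-x_j$ be the cyclic gaps. Let $\overline d_j$ and $\underline d_j$ be the larger and the smaller of $d_{j-1}$ and $d_j$.

*Step 1: screening.* Let $D_j$ be the disk of radius $\overline d_j/10$ centred at $z_j=\zeta_j\pm\overline d_j/4+i\overline d_j$, where the sign points to the larger gap. Let $B_j$ be the disk of radius $\underline d_j/10$ centred at $\zeta_j$. All these disks have disjoint horizontal projections. Fix also two disjoint disks $D_0,D_*$ of radius $1/2$ at height $T-1$.

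Since $5\eta\le\pi/3$,
$$\operatorname{Re}\mathcal V\ge\frac\mu2\sum_j\int_{D_j}e^{e_j\operatorname{Re}h}dM_{e_j}+\frac\mu2\sum_\pm\int_{D_0}e^{\pm\operatorname{Re}h}dM_\pm .$$
Condition on the field outside $D_0$ and the $D_j$. In each of these disks, $2b\phi+\operatorname{Re}h$ is $2b$ times a Dirichlet field plus a harmonic function. By (P) and rotation invariance, replacing the harmonic function by its value at the centre increases the conditional expectation.

Now use $e^{-u}\le u^{-1/2}$ and scaling. The factor of $D_j$ is at most
$$K_1\mu^{-1/2}\,\overline d_j^{\,-1-b^2}\exp\big(-e_j(bc+bX(o'_j)+\tfrac12\operatorname{Re}h(z_j))\big),$$
where $o'_j$ is the uniform probability on $\partial D_j$. The constant $K_1$ is absolute, because the moment of order $-1/2$ of the Dirichlet chaos of the unit disk is bounded uniformly in small $b$.

These factors cancel $e^{bc\sum e_j}$. The bound for $D_0$ is a translate of a fixed integrable function of $c$, so integrating it gives a constant. This also settles the case $n=0$. What remains is a Gaussian expectation, and we obtain
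$$|\mathcal W_\tau|\le Ce^{b^2\mathcal E}\prod_jK_1\mu^{-1/2}\,\overline d_j^{\,-1-b^2}.$$
Here $\mathcal E=\iint\mathsf G(z-w)\varrho(dz)\varrho(dw)$, with $\mathsf G(0)$ read as $k_1(0)$, and
$$\varrho=\sum_je_j\Big(\delta_{x_j+i\chi_j\tau}-\tfrac12o'_j-\tfrac12\bar o'_j\Big).$$
A bar over a measure denotes reflection in the real axis.

Because $\sum\epsilon_j=0$, the charge $\varrho$ is neutral in each half-plane and $\int y\,d\varrho=0$. The first property allowed us to replace $\operatorname{Re}k_2$ by $\mathsf G$. The second shows that $\mathcal E$ is the Green energy on the torus.

*Step 2: the energy.* As in Onsager's inequality, spread each point charge over the circle of radius $\underline d_j/10$ around it. Let $o_j$ be the uniform probability on $\partial B_j$. By harmonicity, $\mathcal E=\tilde{\mathcal E}+\sum_j\log(\underline d_j/10)$, where $\tilde{\mathcal E}$ is the energy of
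$$\tilde\varrho=\tfrac12\sum_je_j(o_j-o'_j+\bar o_j-\bar o'_j)+\tfrac14\sum_j\epsilon_j(o_j-o_{j+1}-\bar o_j+\bar o_{j+1}).$$

Let $f_k$ be the mean of a test function $f$ over the rectangle $S_k=[x_k,x_{k+1}]\times[\tau,\tau+2d_k]$. Applying the Poincaré inequality along a dyadic chain of squares gives, for $k\in\{j-1,j\}$,
$$|o_j(f)-f_k|^2\le C\big(1+\log(\overline d_j/\underline d_j)\big)\int_{B_j\cup S_k}|\nabla f|^2 .$$
The same bound holds for $o'_j$ when $D_j\subset S_k$. These regions have bounded overlap. By the Dirichlet principle $\tilde{\mathcal E}=2\pi\sup_f\tilde\varrho(f)^2/\int|\nabla f|^2$ and the Cauchy–Schwarz inequality,
$$\tilde{\mathcal E}\le C\sum_j\big(1+\log(\overline d_j/\underline d_j)\big),$$
with $C$ absolute.

*Step 3: integration.* For small $b$ we conclude that
$$|\mathcal W_\tau|\le C\prod_j\frac{K_2}{\sqrt\mu\;\overline d_j}\Big(\frac{\overline d_j}{\underline d_j}\Big)^{1/4}=C\prod_j\frac{K_2}{\sqrt\mu\;d_j}\,e^{-\frac14|\log d_j-\log d_{j-1}|},$$
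with $K_2$ absolute. Label the gaps so that $d_{2n}$ is the largest, which forces $d_{2n}\ge\pi/n$. Drop the factor linking $d_{2n-1}$ to $d_{2n}$. Integrating over $\log d_{2n-1},\dots,\log d_2$ in this order gives a factor of at most $8$ each time. The last integral is at most $Cn^{1/4}\int_0^{2\pi}d_1^{-3/4}dd_1$. Summing over the signs proves the first claim.

For a marked configuration we count $x$ as one more point when defining the gaps. One of its two charges is screened by its own disk and the other by $D_*$. This adds at most $C_T+C|\log\underline d|$ to the energy bound, where $\underline d$ is the smaller gap at $x$ and $C$ is absolute. That term is absorbed, since
$$\log(2\pi/\underline d)\le\log(2n+1)+\sum_j\log(\overline d_j/\underline d_j).$$
The circles around $x\pm i\tau$ may intersect, which costs a constant depending on $\tau$. The rest of the proof is unchanged. $\square$

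From now on we assume that $4K^2\sin\eta<1$. Then $I_n$ and $J_n$ decay geometrically in $n$.

### 4.3 The defect is topological

**Lemma 4.3.** *The sum $\sum_nI_n(\tau)$ does not depend on $\tau\in(0,T)$.*

**Proof.** Let $\mathsf Y=\sum_j\chi_j\partial_{x_j}$ and $\mathsf X=\partial_\tau-i\mathsf Y$. Then $\mathsf X\zeta_j=0$ if $\chi_j=1$, and $\mathsf X\bar\zeta_j=0$ if $\chi_j=-1$. Hence $\mathsf X\mathcal K=0$, and by (4.4) $\mathsf Xh(z)=0$ for $y\ne\tau$.

Write $M_\pm(dz)=M_\pm^y(dx)\,dy$. For fixed $c$, the map $f\mapsto M^y_\pm(f)$ is bounded from $L^2(\mathbb T)$ to $L^2$. It is strongly continuous in $y\in(0,T)$, and its norm is integrable in $y$.

When the $x_j$ are distinct, $e^{\pm h(\cdot,y)}$ has one-sided limits in $L^2(\mathbb T)$ at $y=\tau$. Its derivatives in $\tau$ and $x_j$ have norm $O(|y-\tau|^{-1/2-2b^2})$, which is integrable. So $\mathcal V$ is a $C^1$ function of $(\tau,\omega)$ with values in $L^2$. Only the jump at $y=\tau$ contributes to $\mathsf X\mathcal V$:
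$$\mathsf X\mathcal V=-2i\mu\sin\eta\,\big(M_+^\tau(\sigma e^{h_0})-M_-^\tau(\sigma e^{-h_0})\big).$$

We may differentiate $\mathcal W_\tau$ under the integral, because $\operatorname{Re}\mathcal V\ge0$ and $\|e^{-\mathcal V}\|_2$ decays faster than any exponential in $c$. By Girsanov's formula, inserting $M^\tau_e(dx)$ at $\zeta=x+i\tau$ adds $4b^2e\,G(\cdot,\zeta)$ to $h$. It also produces the factor $\exp(2bec+2b^2k_1(0)+2b^2k_2(2i\tau))$. Together with $e^{eh_0(x)}$, these are exactly the changes caused by marking $(x,e)$. Thus
$$\partial_\tau\mathcal W_\tau=i\mathsf Y\mathcal W_\tau+2i\mu\sin\eta\sum_e\int_{\mathbb T}e\,\sigma(x)\mathcal W_\tau(\omega;x,e)\,dx .\tag{4.6}$$

If all $\chi_j$ are equal, then $\mathsf Y\mathcal W_\tau=0$ by rotation invariance. Otherwise almost every orbit of $\mathsf Y$ is a segment, and at each of its ends exactly one pair of neighbours with $\chi_j=-\chi_{j+1}$ collides. Since $\epsilon_j=-\epsilon_{j+1}$, such a pair has $e_j=e_{j+1}=e$. At the collision $\mathcal W_\tau$ converges to $\mathcal W_\tau(\omega';x,e)$ with $\omega'\in\mathcal X_{n-1}$. Every marked configuration arises once in this way. The outward flux of $\mathsf Y$ there is $\chi_j-\chi_{j+1}=-2e\,\sigma'(x)$, where $\sigma'$ is the sign function of $\omega'$.

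Integrate (4.6) over $[\tau_1,\tau_2]$ and along each orbit, and then over the orbits. Every resulting term is absolutely integrable by Lemma 4.2. With $J_{-1}=0$ we get
$$I_n(\tau_2)-I_n(\tau_1)=2i\int_{\tau_1}^{\tau_2}\big(\mu\sin\eta\;J_n-\kappa_+\kappa_-J_{n-1}\big)\,d\tau .$$
Since $\kappa_+\kappa_-=\mu\sin\eta$ and $J_n\to0$, the sum over $n$ telescopes to zero. $\square$

### 4.4 The defect on the boundary

Let
$$A_+=\begin{pmatrix}-\nu_+e^{-i\eta}&\kappa_-\\ \kappa_+&-\nu_+e^{i\eta}\end{pmatrix},\qquad A_-=\begin{pmatrix}-\nu_-e^{i\eta}&\kappa_+\\ \kappa_-&-\nu_-e^{-i\eta}\end{pmatrix}.$$
Let $\mathcal T^\nu_\xi$ be the trace of the ordered exponential of $A_+d\ell_++A_-d\ell_-$ around $\mathbb T$, ordered from left to right. Expanding in the off-diagonal entries gives
$$\mathcal T_\xi^\nu=\sum_n\int_{\mathcal X_n}\exp\Big(-\sum_\pm\nu_\pm\int e^{\mp i\eta\sigma}d\ell_\pm\Big)\prod_j\kappa_{\chi_j}\ell_{e_j}(dx_j).\tag{4.7}$$
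If $\min\nu_\pm\cos\eta\ge\max|\kappa_\pm|$, the series of absolute values is at most $2$. This condition holds for our parameters.

**Lemma 4.4.** *As $\tau\to0$, $\sum_nI_n(\tau)\to Z_T[\mathcal T^\nu_\xi,B_{\nu'}]$.*

**Proof.** By Lemma 4.2 we may fix $\omega$. By (4.2), $\psi\to\bar\sigma$ for $y>0$, and $\psi\to\bar\sigma-2\sigma$ on $y=0$. Dominated convergence shows that $\mathcal V$ converges in $L^1$ for each $c$.

We have $k_2(x+i0)=\mathsf G(x)+i\,\mathsf s(x)$, with $\mathsf s(x)=\sum_{n\ge1}n^{-1}\sin nx$. By (4.3) and the oddness of $\mathsf s$, the phase of $\mathcal K$ tends to
$$\frac{b^2}2\sum_{i,j}(e_i+\epsilon_i)(e_j-\epsilon_j)\,\mathsf s(x_i-x_j)=-b^2\sum_{i,j}e_i\epsilon_j\,\mathsf s(x_i-x_j)=\frac{\eta\bar\sigma}2\sum_ie_i .$$
So in the limit $\bar\sigma$ appears only through $2bc+i\eta\bar\sigma$. We remove it by shifting the contour in $c$. During the shift all couplings keep a positive real part.

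Finally, $G(x,x')=2\mathsf G(x-x')$ on the boundary. The resulting expression is therefore Girsanov's formula for the corresponding term of (4.7). $\square$

**Proof of Theorem 4.1.** Lemmas 4.3 and 4.4 and the symmetry (4.5) give
$$Z_T[\mathcal T_\xi^\nu,B_{\nu'}]=Z_T[\mathcal T_\xi^{\nu'},B_\nu].$$
By Lemma 2.2, the ratio $\mathbf t(\xi)=\langle\mathcal T^\nu_\xi\rangle/F(\nu_+,\nu_-)$ does not depend on $\nu_\pm\ge\nu_c$. Taking $\nu_\pm$ large extends $\mathbf t$ to an even holomorphic function on $\mathbb C\setminus\{0\}$. Set $t(v)=\mathbf t(ie^{v/2})$. The choice $\nu_\pm=\nu_c\cosh(x/2)$ gives $|t(x+iy)|\le2\langle1\rangle/\mathcal F(x,0)$.

Now let $v$ be real and close to $0$. Take $\xi=ie^{v/2}$ and $\nu_\pm=\nu_c\cosh u_\pm$, with $u_\pm=(v\pm w)/2$. The vector $(1,e^{-w/2})^{\mathsf T}$ is an eigenvector of both $A_\pm$, with eigenvalues $-\nu_c\cosh(u_\pm-i\eta)$. The other eigenvalues are $-\nu_c\cosh(u_\pm+i\eta)$. The two matrices are thus simultaneously triangular, and
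$$\mathcal T^\nu_\xi=B_{\nu_c\cosh(u_\pm+i\eta)}+B_{\nu_c\cosh(u_\pm-i\eta)} .$$
This is (4.1) for small real $v$, and analytic continuation gives the general case. Equation (4.1) also shows that $t$ is even and real on $\mathbb R$. $\square$

## 5 Solution of Baxter's equation

For a solution $Y_r$ of (1.4) define
$$\log\mathcal Q_r(\theta)=-\frac{r\cosh\theta}{2\sin\pi p}+\int_{\mathbb R}\frac{\log(1+Y_r(\theta'))}{2\pi\cosh(\theta-\theta')}\,d\theta' .\tag{5.1}$$

**Theorem 5.1.** *Let $r=2\pi m$, with $m$ given by (1.2). Equation (1.4) has a unique positive continuous solution vanishing at infinity, and this solution is even and decreasing on $\mathbb R_+$. There is $W>0$ such that*
$$\mathcal F(v,w)=W\,\mathcal Q_r(\rho v)\,\mathcal Q_r(\rho w)\qquad(v,w\in\mathbb R).$$

We write $v=x+iy$. A decreasing convex function is Lipschitz away from the left end of its domain. So Proposition 3.1 and Theorem 3.2 give
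$$\log\mathcal F(x,0)=\mathfrak f\big((\nu_c/2)^{2\rho}e^{\rho|x|}\big)+O(1).\tag{5.2}$$

We shall use the following remark twice.

**Remark 5.2.** An even, zero-free entire function $f$ with period $2i\eta$ and $\log|f|\le Ce^{|x|}$ is constant. Indeed, $\log f$ is periodic by evenness, so it is a Laurent series in $e^{\pi v/\eta}$. The bound on its real part leaves only the constant term.

### 5.1 Factorization

**Lemma 5.3.** *We have $\mathcal F(v,w)=Q(v)Q(w)$, where $Q$ is even, entire and positive on $\mathbb R$. For $|y|\le\pi$, the modulus $|Q(x+iy)|$ is strictly increasing in $|y|$ and decreasing in $|x|$.*

**Proof.** Fix $w\in\mathbb R$. By (4.1), the function
$$\mathcal F(v+i\eta,w)\mathcal F(v-i\eta,0)-\mathcal F(v-i\eta,w)\mathcal F(v+i\eta,0)$$
has period $2i\eta$. It tends to $0$ as $|x|\to\infty$, so it vanishes identically. Hence $f=\mathcal F(\cdot,w)/\mathcal F(\cdot,0)$ has period $2i\eta$.

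By Proposition 2.3, neither the numerator nor the denominator vanishes for $|y|<\pi/2$. Apply Harnack's inequality to the positive harmonic function $\log(\langle1\rangle/|\mathcal F(\cdot,0)|)$ and use (5.2). This gives $\log|f|\le Ce^{\rho|x|}$. By Remark 5.2, $f$ is constant.

The factorization follows, with $Q=\mathcal F(\cdot,0)/\sqrt{\mathcal F(0,0)}$. The equation
$$t(v)Q(v)=Q(v+2i\eta)+Q(v-2i\eta)\tag{5.3}$$
extends $Q$ to an entire function, with $\log|Q|\le Ce^{\rho|x|}$ in every horizontal strip.

For real $x$ we have $F(\nu_c\cosh x,\nu_c\cosh u)=Q(x+u)Q(x-u)$. The right side is an even entire function of $u$. So the Laplace transform $\nu_-\mapsto F(\nu_c\cosh x,\nu_-)$ continues analytically along $(-\nu_c,\infty)$. By Landau's theorem on Laplace transforms of positive measures, it converges there. Thus
$$|Q(x+iy)|^2=\big\langle\exp(-\nu_c|\ell_+|\cosh x-\nu_c|\ell_-|\cos y)\big\rangle$$
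for $|y|<\pi$, and for $|y|=\pi$ by monotone convergence. This gives the monotonicity. $\square$

### 5.2 The zeros of the transfer matrix

**Proposition 5.4.** *All zeros of $t$ are real modulo $2\pi i$.*

**Proof.** Let $q=\log Q$. By Lemma 5.3 and (5.2), $q$ is holomorphic for $|y|<\pi$, and $|q|\le Ce^{\rho|x|}$ for $|y|\le2$. By (5.2), the convexity of $\mathfrak f$ and the monotonicity of $q$,
$$q(x)\le e^{-\rho}q(x+1)+C\qquad(x\in\mathbb R).\tag{5.4}$$

Put $\mathfrak a(v)=Q(v-2i\eta)/Q(v+2i\eta)$. Then $|\mathfrak a|<1$ for $0<y\le\pi-2\eta$, and there
$$\log t(v)=q(v+2i\eta)-q(v)+\log(1+\mathfrak a(v)).$$
Since $t(\bar v+2\pi i)=\overline{t(v)}$, all zeros $v_k$ of $t$ with $0<y<2\pi$ satisfy $|y-\pi|<2\eta$.

By Vitali's theorem, $e^{-\rho N}q(N+v)\to-a(\nu_c/2)^{2\rho}e^{\rho v}$ locally uniformly in $|y|<2$ as $N\to\infty$. Since $a>0$, the function $\mathfrak a$ decays doubly exponentially on the line $y=1$. So $\log(1+\mathfrak a)$ is integrable on that line.

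*A counting formula.* Let $\psi$ be entire, real on $\mathbb R$, and $O(e^{-2\rho|x|})$ in horizontal strips. Apply the argument principle in $1<y<2\pi-1$. The vertical sides tend to zero along a suitable sequence, because $\log|t|\le Ce^{\rho|x|}$ everywhere and $\log|t|\ge-Ce^{\rho|x|}$ on $y=1$. After an integration by parts,
$$\sum_k\psi(v_k-i\pi)=-\frac1\pi\operatorname{Im}\int_{\mathbb R+i}\psi'(v-i\pi)\log t(v)\,dv .$$
Move the contours in the two terms containing $q$ so that $q$ is evaluated on $\mathbb R$. With $\partial=d/dx$ this gives
$$\sum_k\psi(v_k-i\pi)=\frac2\pi\int_{\mathbb R}q\,\sin(\eta\partial)\cos((\pi+\eta)\partial)\psi'\,dx+O\Big(\sup_{y=1-\pi}|\psi'|\Big).\tag{5.5}$$

*The test function.* For large $N$ put
$$g(u)=\big(\rho^{-1}\sinh\rho u-u\big)1_{u>0},\qquad\vartheta=\frac{\cosh\rho N-1}{\cosh\rho(N+1)-1}=e^{-\rho}+O(e^{-\rho N}),$$
and $\omega(x)=\vartheta\,g(N+1-|x|)-g(N-|x|)$.

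Then $\omega'(0)=0$, and $\omega'\le0$ on $\mathbb R_+$ because $\sinh$ is log-concave. Hence $\omega\ge0$. Moreover $|\omega'|\le C$ uniformly in $N$, and $\omega(0)=(1-\vartheta)N+O(1)$. Finally,
$$\partial^2(1-\rho^{-2}\partial^2)\omega=\delta_N+\delta_{-N}-\vartheta(\delta_{N+1}+\delta_{-N-1})-2(1-\vartheta)\delta_0 .$$
Define $\psi$ by its Fourier transform:
$$\hat\psi(\xi)=\hat\omega(\xi)\,e^{-\xi^2/2}\,\frac{\eta\xi}{\sinh\eta\xi}\cdot\frac{1+\xi^2/\rho^2}{\cosh(\pi+\eta)\xi}.$$
Since $(\pi+\eta)\rho=\pi/2$, this is holomorphic for $|\operatorname{Im}\xi|<3\rho$. So $\psi$ is admissible, and the error term in (5.5) is bounded uniformly in $N$.

Let $\tilde q$ be the convolution of $q$ with the standard Gaussian. The main term in (5.5) equals
$$\frac{4\eta}\pi\big(\tilde q(N)-\vartheta\tilde q(N+1)-(1-\vartheta)\tilde q(0)\big).$$
By (5.4) it is bounded above uniformly in $N$.

*Positivity.* For $|s|\le2\eta$ we have
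$$\frac{(1+\xi^2/\rho^2)\cosh s\xi}{\cosh(\pi+\eta)\xi}=\prod_{k\ge1}\frac{1+\big(\frac{2s\xi}{\pi(2k-1)}\big)^2}{1+\big(\frac{2(\pi+\eta)\xi}{\pi(2k+1)}\big)^2}.$$
Each factor has the form $(1+A\xi^2)/(1+B\xi^2)$ with $0\le A\le B$, so it is a characteristic function. The same is true of $\eta\xi/\sinh\eta\xi$. Hence $\operatorname{Re}\psi(\cdot+is)$ is the convolution of $\omega$ with a probability measure that does not depend on $N$.

Every term on the left of (5.5) therefore has a nonnegative real part, which tends to infinity with $N$. Since the right side is bounded above, there are no zeros $v_k$. $\square$

### 5.3 The integral equation

The last ingredient is a comparison principle for (1.4). Note that $\Phi$ is an even probability density.

**Lemma 5.5.** *Let $Y_1,Y_2$ be positive continuous solutions of $\log Y_i=f_i+\Phi*\log(1+Y_i)$, with $f_1\le f_2$. If $Y_1$ vanishes at infinity, then $Y_1\le Y_2$.*

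**Proof.** Otherwise $\log\frac{1+Y_1}{1+Y_2}$ attains a positive maximum $M$. At that point $\log(Y_1/Y_2)>M$, while the equations give $\log(Y_1/Y_2)\le M$. $\square$

**Proof of Theorem 5.1.** *Step 1: the quantum Wronskian.* The function $t$ is an entire function of $\cosh v$ of order at most $\rho<1$. Also $t(0)=2Q(2i\eta)/Q(0)>2$. By Proposition 5.4 and Hadamard's theorem,
$$t(v)=t(0)\prod_k\frac{c_k-\cosh v}{c_k-1},\qquad c_k>1 .$$
So $|t|>2$ for $\pi/2\le y\le3\pi/2$. By Lemma 5.3 and induction with (5.3), it follows that
$$|Q(v+2i\eta)|>|Q(v)|>0\qquad(0\le y\le3\pi/2).\tag{5.6}$$

Since $t$ is $2\pi i$-periodic, the functions $Q(\cdot\pm i\pi)$ solve the same difference equation. Hence
$$W(v)=Q(v+i\pi+i\eta)Q(v-i\pi-i\eta)-Q(v+i\pi-i\eta)Q(v-i\pi+i\eta)$$
has period $2i\eta$. By (5.6) it has no zeros for $|y|\le\eta$, and it is positive on $\mathbb R$. By Remark 5.2 it is a positive constant.

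*Step 2: the TBA equation.* Put $\mathcal Q(\theta)=Q(\theta/\rho)/\sqrt W$ and $Y(\theta)=|\mathcal Q(\theta+i\pi/2-i\pi p)|^2$. Step 1 says that $|\mathcal Q(\theta\pm i\pi/2)|^2=1+Y(\theta)$ for real $\theta$. By Lemma 5.3 and its proof, $Y$ is even and decreases to $0$ on $\mathbb R_+$.

By (5.6), $\log|\mathcal Q|$ is harmonic and $O(e^{|\operatorname{Re}\theta|})$ in the strip $|\operatorname{Im}\theta|\le\pi/2$. Being even, it differs from the Poisson integral of its boundary values by a multiple of $\operatorname{Re}\cosh\theta$. This is (5.1) for some real $r$. Adding (5.1) at the two points $\theta\pm i(\pi/2-\pi p)$ gives (1.4). Uniqueness follows from Lemma 5.5. Comparing (5.1) with (5.2), we find
$$r=4a\sin\pi p\;(\nu_c/2)^{2\rho}.\tag{5.7}$$

*Step 3: the limit $\mu\to0$.* It remains to compute $a$. Let $Y_*$ and $\mathcal Q_*$ be the functions of Proposition A.1.

The function $Y_r(\theta+\log\frac2r)$ solves (1.4) with source $-e^\theta-\frac{r^2}4e^{-\theta}$. By Lemma 5.5 it increases as $r\downarrow0$ to a limit $Y_\circ\le Y_*$. By monotone convergence, $\mathcal Q_r(\theta+\log\frac2r)$ tends to a limit $\mathcal Q_\circ$, and the pair $(Y_\circ,\mathcal Q_\circ)$ satisfies (A.1).

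As $\mu\to0$ we have $\lambda_0\to0$. From $1=e^{\lambda_0}\mathbb E_0[e^{-V_1}\Omega(\phi^1)]$ and $\Omega\le1$, it follows that $\Omega\to1$ locally in $P$-measure. By the formula that defines $\Omega$ everywhere, $\Omega\to1$ pointwise. Thus $F(\nu,\nu)\to Z(\nu)$ locally uniformly in $\nu>0$, and by (5.7)
$$\mathcal Q_\circ(\theta)=\text{const}\cdot Z(\nu),\qquad\text{where}\quad a\nu^{2\rho}=\frac{e^\theta}{2\sin\pi p}.\tag{5.8}$$

Integrating over $c$ gives $Z(\nu)=\frac2b\mathbb EK_0(2\nu\sqrt{|\ell_+||\ell_-|})$, with the chaos taken at $c=0$. Remy's theorem [Re] states that
$$\mathbb E|\ell_+|^s=(2\pi)^s\,\Gamma(1-sb^2)/\Gamma(1-b^2)^s\qquad(s<b^{-2}).$$
With $\gamma_E$ Euler's constant, we obtain as $\nu\to0$
$$Z(\nu)=-\frac2b\Big(\log\nu+(1+b^2)\gamma_E+\log\frac{2\pi}{\Gamma(1-b^2)}\Big)+o(1).\tag{5.9}$$

By (5.9) and (A.2), $\log(\mathcal Q_*/\mathcal Q_\circ)$ is bounded, and by (A.1) it tends to $0$ at $+\infty$. Since $\Phi\le C/\cosh$, the function $\delta=\log(Y_*/Y_\circ)\ge0$ has the same two properties. It also satisfies $\delta\le\Phi*\delta$. So $\delta$ is a bounded submartingale along the random walk with step density $\Phi$. This walk has $\limsup=+\infty$, which forces $\delta=0$. Hence $Y_\circ=Y_*$ and $\mathcal Q_\circ=\mathcal Q_*$.

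*Step 4: the constant.* In the notation of Appendix A, (5.8) reads $Sk=a\nu^{2\rho}$. Matching (5.9) with (A.2) gives
$$a=\frac S{p^p(1-p)^{1-p}}\Big(\frac{2\pi}{\Gamma(1-b^2)}\Big)^{2\rho}.$$
Insert this in (5.7), and use $(\pi\nu_c/\Gamma(1-b^2))^2=\pi\mu\Gamma(b^2)/\Gamma(1-b^2)$. The result is $r=2\pi m$. $\square$

## 6 The ground state energy and the mass gap

### 6.1 The limits of the TBA energy

**Lemma 6.1.** *As $r\to0$, $e(r)\to-\pi/6$. As $r\to\infty$, $\int\cosh\theta\log(1+Y_r)\,d\theta=e^{-r(1+o(1))}$.*

**Proof.** Let $f=\log Y_r$ and $\mathcal L=\log(1+Y_r)$, with values $f_0$ and $\mathcal L_0$ at $0$. Put $D=\mathcal L_0-\mathcal L\ge0$. Equation (1.4) at $\theta=0$ reads
$$r+\int D\Phi=\mathcal L_0-f_0\le e^{-f_0}.\tag{6.1}$$
For large $r$ this gives $\mathcal L\le1/r$. So $Y_r=e^{-r\cosh\theta}(1+o(1))$, which proves the second claim.

For the first claim we use the dilogarithm argument of [Z1]. As $r\to0$ we have $f_0\to\infty$, because $Y_\circ=Y_*$ is unbounded. Differentiate (1.4), multiply by $\mathcal L$ and integrate over $\mathbb R_+$:
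$$\int_0^\infty r\sinh\theta\,\mathcal L\,d\theta=\int_{-\infty}^{f_0}\log(1+e^u)\,du+\iint_{\mathbb R_+^2}\mathcal L(\theta)\mathcal L(\theta')\Phi'(\theta+\theta')\,d\theta\,d\theta' .$$
The first term on the right is $f_0^2/2+\pi^2/6+o(1)$.

In the second term, substitute $\mathcal L=\mathcal L_0-D$ and use $|\Phi'(\theta+\theta')|\le C\Phi(\theta)\Phi(\theta')$. By (6.1) it equals $-\mathcal L_0^2/2+\mathcal L_0(\mathcal L_0-f_0-r)+o(1)$. Again by (6.1), $\mathcal L_0-f_0\to0$ and $r\mathcal L_0\to0$. So the right side tends to $\pi^2/6$. Replacing $\sinh$ by $\cosh$ changes the left side by at most $r\mathcal L_0$. $\square$

### 6.2 Proof of the main theorem

**Proof of Theorem 1.1.** *Step 1: the energy up to a factor.* Let $\nu=\nu_c\cosh(\theta/2\rho)\to\infty$ and $L=\nu^{2\rho}$. By (5.7), $re^\theta=4a\sin\pi p\,L(1+O(\nu^{-2}))$, and $L\nu^{-2}=o(1/L)$. Expanding (5.1) gives
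$$\log F(\nu,\nu)=C(\mu)-aL-\frac{e(r)+o(1)}{2a\sin\pi p\;L}.$$

Subtract this expansion for two couplings $\mu,\mu'$, and compare with Theorem 3.2, where $Z(\nu)$ cancels. The constant terms must agree, so
$$L\,s(\nu)\big(\lambda_0(\mu)-\lambda_0(\mu')+o(1)\big)=\frac{e(r)-e(r')+o(1)}{2a\sin\pi p}.$$
Neither $\lambda_0$ nor $e$ is constant, so $Ls(\nu)$ has a finite positive limit. Let $\mu'\to0$ and use Lemma 6.1. We find a constant $A=A(b)>0$ such that
$$2\pi\lambda_0(\mu)=A\big(e(2\pi m)+\pi/6\big)\qquad\text{for all }\mu>0 .\tag{6.2}$$

In particular Proposition 3.3 applies. With $\Delta(R)=E_1(R)-E_0(R)$, it gives
$$R\,\Delta(R)\to\infty\qquad(R\to\infty).\tag{6.3}$$
By (2.2) and (6.2),
$$E_0(R)=A\Big(\frac{m^2R}{8\sin\pi p}-\varepsilon(R)\Big)+(A-1)\frac\pi{6R},$$
where $\varepsilon(R)=\frac m{2\pi}\int\cosh\theta\log(1+Y_{mR})\,d\theta=e^{-mR(1+o(1))}$.

*Step 2: Nelson's symmetry.* Let $\eta_D$ be Dedekind's function. The Feynman–Kac formula gives
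$$\operatorname{Tr}e^{-TH_R}=\frac1{2\pi\sqrt{T/R}\;\eta_D(iT/R)^2}\int_{\mathbb R}\mathbb E\,e^{-\mu(M_++M_-)(\text{torus})}\,dc<\infty ,$$
where the field is $c$ plus the free field on the $R\times T$ torus. By the modular identity for $\eta_D$, this expression is symmetric in $R$ and $T$.

Put $\Sigma(T,R)=\sum_{j\ge1}e^{-T(E_j(R)-E_0(R))}$. The symmetry reads
$$\log\frac{1+\Sigma(T,R)}{1+\Sigma(R,T)}=A\big(R\varepsilon(T)-T\varepsilon(R)\big)+(A-1)\frac\pi6\Big(\frac TR-\frac RT\Big).\tag{6.4}$$
We also have
$$\Sigma(T',R)\le e^{-(T'-T)\Delta(R)}\,\Sigma(T,R)\qquad(T'\ge T).\tag{6.5}$$

By (6.3)–(6.5),
$$\Sigma(2R,2R)\le o(1)\,\Sigma(R,2R)\le o(1)\big(1+\Sigma(R,R)\big).$$
Since $\Sigma(R,R)$ is locally bounded, it follows that $\Sigma(R,R)\to0$. Then $\Sigma(4R,R)\to0$, so $\Sigma(R,4R)$ is bounded by (6.4). By (6.5), both $\Sigma(2R,4R)$ and $\Sigma(4R,2R)$ tend to $0$. Now (6.4) forces $A=1$, which proves (i).

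*Step 3: the gap.* Let $T$ be $R^{1/3}$ or $2R^{1/3}$. By (6.3) and (6.5), $\Sigma(R,T)\le e^{-R/2T}$ for large $R$. So (6.4) gives $\Sigma(T,R)=e^{-mT(1+o(1))}$.

Take $T=R^{1/3}$. From $e^{-T\Delta(R)}\le\Sigma(T,R)$ we get $\Delta(R)\ge m-o(1)$. From $\Sigma(2T,R)\le e^{-T\Delta(R)}\Sigma(T,R)$ we get $\Delta(R)\le m+o(1)$. This proves (ii). $\square$

### 6.3 The model on the plane

**Proof of Corollary 1.2.** Let $S_D$ be the two-point function with zero boundary conditions in $D=(-K,K)^2$. By [ABBD], as $K\to\infty$ it increases to the two-point function of a measure that satisfies the Osterwalder–Schrader axioms and has a mass gap $m_{\rm ph}>0$. Let $S_R$ be the two-point function on the infinite cylinder of circumference $R$. By Simon's theorem [S, Theorem VIII.36], which rests on the FKG inequality, $m_{\rm ph}$ and $\Delta(R)$ are the exponential decay rates of the respective two-point functions.

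The Griffiths inequalities give $S_D\le S_R$ for $R>2K$. For the normalized ground state, the vector $\phi(f)\Omega$ is orthogonal to $\Omega$ and has energy $C\|f\|_2^2$ above $E_0(R)$. Hence
$$S_R(f\otimes\delta_0,f\otimes\delta_y)\le C\|f\|_2^2\,\Delta(R)^{-1}e^{-\Delta(R)y}.$$
Letting $R\to\infty$ and then $K\to\infty$, we get $m_{\rm ph}\ge m$.

For the converse, use the lattice approximation of a long cylinder. Let $u(z)=\mathbb E[\phi(z)\phi(f)]$ with $f\ge0$. If $f$ is supported outside $z+D$, the Simon–Lieb inequality [BFS] gives
$$u(z)\le\delta_K\max_{z+\partial D}u ,$$
where $\delta_K$ is the flux of $S_D(0,\cdot)$ through $\partial D$.

By integration by parts and the first Griffiths inequality, two-point functions are subharmonic off the diagonal. So their point values are bounded by local averages. Testing against a cutoff function also gives
$$\delta_K\le C\int_{\operatorname{dist}(z,\partial D)<1}S_D(0,z)\,dz .$$
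In the continuum limit this is at most $CKe^{-m_{\rm ph}K}$. Iterating the Simon–Lieb inequality, we get $\Delta(R)\ge m_{\rm ph}-K^{-1}\log(CK)$ for $R>2K$. Letting $R\to\infty$ and then $K\to\infty$ gives $m\ge m_{\rm ph}$. $\square$

## A The generalized Mathieu equation

The following solution of the massless TBA equation is due to Al. Zamolodchikov [Z4]. We include a proof because we need its constants. Put $p'=1-p=2\rho$ and
$$S=\frac{4\pi^{3/2}}{\Gamma(p/2)\Gamma(p'/2)\sin\pi p},\qquad k=\frac{e^\theta}{2S\sin\pi p}.$$

**Proposition A.1.** *There are positive continuous functions $Y_*,\mathcal Q_*$ on $\mathbb R$, with $Y_*(-\infty)=\infty$ and $Y_*(+\infty)=0$, such that*
$$\log Y_*=-e^\theta+\Phi*\log(1+Y_*),\qquad\log\mathcal Q_*=-Sk+\frac1{2\pi\cosh}*\log(1+Y_*).\tag{A.1}$$
*As $\theta\to-\infty$,*
$$\mathcal Q_*=-\frac{\log k+\gamma_E+p\log p+p'\log p'}{\pi\sqrt{pp'}}+o(1).\tag{A.2}$$

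**Proof.** Consider the equation $\psi''=(e^{2\alpha+x/p}+e^{2\beta-x/p'})\psi$. Volterra iteration gives solutions
$$\psi_+\sim K_0(2pe^{\alpha+x/2p})\quad(x\to+\infty),\qquad\psi_-\sim K_0(2p'e^{\beta-x/2p'})\quad(x\to-\infty).$$
These asymptotics hold for $|\operatorname{Im}\alpha|<3\pi/2$ and $|\operatorname{Im}\beta|<3\pi/2$ respectively. By translation in $x$, the solution $\psi_+$ is entire in $(\alpha,e^{2\beta})$, and $\psi_-$ is entire in $(e^{2\alpha},\beta)$. For the same reason their Wronskian is an entire function $\mathcal D$ of $\vartheta=p\alpha+p'\beta$.

Since $K_0(e^{i\pi}z)=K_0(z)-i\pi I_0(z)$, the Wronskian of $\psi_+(\alpha)$ and $\psi_+(\alpha+i\pi)$ is $-i\pi/2p$. That of $\psi_-(\beta)$ and $\psi_-(\beta+i\pi)$ is $i\pi/2p'$. The Plücker identity for these four solutions gives
$$\mathcal D(\vartheta)\mathcal D(\vartheta+i\pi)-\mathcal D(\vartheta+i\pi p)\mathcal D(\vartheta+i\pi p')=\frac{\pi^2}{4pp'} .$$

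Put $\mathcal Q_*(\theta)=\frac2\pi\sqrt{pp'}\,\mathcal D(\log k)$ and $Y_*(\theta)=|\mathcal Q_*(\theta+i\pi/2-i\pi p)|^2$. The last identity says that $|\mathcal Q_*(\theta\pm i\pi/2)|^2=1+Y_*(\theta)$ for real $\theta$.

Take $\alpha=\beta=\log k$, so that the equation is $\psi''=k^2f\psi$ with $f=e^{x/p}+e^{-x/p'}$. A zero of $\mathcal Q_*$ with $\operatorname{Re}k>0$ would give a decaying solution with $\int|\psi'|^2+k^2\int f|\psi|^2=0$, which is impossible. So $\mathcal Q_*$ has no zeros in the strip $|\operatorname{Im}\theta|\le\pi/2$.

As $k\to0$ with $\operatorname{Re}k\ge0$, the Volterra equations give, in $C^1$ near $x=0$ and up to a positive power of $k$,
$$\psi_+=-\log(pk)-\gamma_E-\frac x{2p},\qquad\psi_-=-\log(p'k)-\gamma_E+\frac x{2p'} .$$
This proves (A.2), uniformly in the strip.

As $k\to\infty$ with $\operatorname{Re}k\ge0$, the Liouville–Green approximation [O, Chapter 6] applies, because $f^{-1/4}(f^{-1/4})''$ is integrable. It gives $\mathcal Q_*=e^{-S'k}(1+O(1/k))$. Here $-S'$ is the finite part of $\int\sqrt f\,dx$, a continued beta integral:
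$$S'=-pp'\,\frac{\Gamma(-p/2)\Gamma(-p'/2)}{\Gamma(-1/2)}=S .$$

Thus $\log\mathcal Q_*+Sk$ is holomorphic in the strip and has at most logarithmic growth. Its real part on the boundary is $\frac12\log(1+Y_*)$. The Poisson formula gives the second equation in (A.1). Adding its values at $\theta\pm i(\pi/2-\pi p)$ gives the first. $\square$
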